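\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{observation}{Observation}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{fact}{Fact}
\newtheorem*{remark}{Remark}
\newcommand{\TP}{\mathrm{TP}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\points}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{On the cost of allowing false positives\\ when agents can both game and improve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to choose acceptance criteria for $n$ agents who respond to them by improving or by gaming. Ahmadi, Beyhaghi, Blum and Naggita showed that, given $m$ candidate criteria, true positives can be maximized efficiently if no false positive is allowed, and that the problem is NP-hard with a budget of $k$ false positives. We determine how well the budgeted problem can be approximated, up to a factor $n^\eps$.

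A simple algorithm incurs at most $\Lambda=\min\{km,n\}$ false positives and misses the optimum by at most $\Lambda$ true positives. We prove that improving either guarantee to $\Lambda/n^\eps$ is NP-hard for $k=n^\gamma$ and $m=n^\mu$, for all $0<\gamma<1$ and $\mu>0$. Under the Exponential Time Hypothesis it is also impossible in time $f(k)\,\mathrm{poly}(n)$. The pair of guarantees remains optimal in the finite-point linear model with four features, and the factor $m$ is optimal for efficient learning. The main tool is a monotone circuit that list-decodes a disperser. It also shows that Minimum Monotone Satisfying Assignment is NP-hard to approximate within $(\text{circuit size})^{1-\eps}$.
\end{abstract}

\section{Introduction}

Consider a licensing board that must decide which examinations to recognize. Each candidate will take the recognized examination that is easiest for them. Some candidates pass by learning the profession, and others by learning only the test. If the board refuses to license even one unqualified candidate, it may have to drop an examination that serves thousands of people well. It would rather tolerate a few mistakes. How much of the resulting benefit can it obtain with an efficient algorithm?

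Ahmadi, Beyhaghi, Blum and Naggita~\cite{ABBN} introduced two formulations of this situation.

\begin{description}
\item[General Discrete Model:] Each of $n$ agents ranks the criteria it can afford among $m$ candidates. Each of these criteria either makes the agent qualified or does not. The designer offers a set of criteria, and every agent takes its favorite.
\item[Linear Model:] Agents and criteria are points of $\mathbb{R}^d$, and qualification is a linear threshold function. Movement changes qualification only along some of the coordinates.
\end{description}

Their Theorem~1 gives an efficient algorithm that maximizes true positives with no false positive. Their Theorem~2 shows that the problem is NP-hard when $k$ false positives are allowed. The hard instances are maximum coverage instances of unbounded dimension, so they leave room for a constant-factor approximation.

We extend the algorithm to every $k$ and prove that the extension is essentially optimal. With $\Lambda=\min\{km,n\}$, it has at most $\Lambda$ false positives and loses at most $\Lambda$ true positives (Theorem~\ref{thm:alg}). Our main result, Theorem~\ref{thm:main}, is the matching lower bound. Suppose that some set of criteria produces at most $k$ false positives and makes \emph{all other agents} true positives. It is still NP-hard to find \emph{any} nonempty set with at most $\Lambda/n^\eps$ false positives. In particular, $n^\eps$ false positives cannot be distinguished from $n^{1-\eps}$. Every constant budget can be handled exactly in polynomial time, but under a necessary hypothesis the same lower bound applies once the budget is unbounded. We obtain corresponding bounds for learning and for the linear model in $\mathbb{R}^4$.

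We do not determine the bound more finely than the factor $n^\eps$. Some slack is needed, since the term $km$ can be improved by a logarithmic factor. We also leave the linear model in dimensions two and three open.

\subsection{Related Work}

Hardt et al.~\cite{HMPW} study classification of agents who game. Kleinberg and Raghavan~\cite{KR} and Haghtalab et al.~\cite{HILW} study agents who can also improve. For the budgeted problem we know of no result beyond the NP-hardness in~\cite{ABBN}, which is also the result reported in Naggita's recent thesis~\cite{Nag}.

Aouad et al.~\cite{AFLS} prove near-linear inapproximability for assortment optimization with ranked preferences, by a reduction from independent set. They maximize revenue. Our difficulty is to find a large gap in the number of \emph{violations}, on instances where almost every agent can be served correctly.

Our proof goes through Minimum Monotone Satisfying Assignment (MMSA): given a circuit of AND and OR gates, find an accepted input with the fewest ones. Alekhnovich et al.~\cite{ABMP} proved it hard to approximate, and we use their idea of amplifying a gap by composing a circuit with itself. To our knowledge the best earlier NP-hardness factor for circuits of size $s$ is $2^{\log^{1-o(1)}s}$, due to Dinur and Safra~\cite{DS}. Charikar, Naamad and Wirth~\cite{CNW} obtain $s^{1/3-\eps}$ under a planted dense subgraph conjecture. Chlamt\'a\v{c}, Makarychev and Vakilian~\cite{CMV} give algorithms for bounded depth and sketch an $s^{1-\eps}$ integrality gap. We prove $s^{1-\eps}$ NP-hardness.

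Umans~\cite{Uma} obtained polynomial NP-hardness for a variant of MMSA in which the circuit may use negations and is only promised to compute a monotone function. Encoding a witness by its neighborhood in a disperser is his idea. Our reduction cannot use negations, and our main contribution is to carry out the decoding without them.

Marx~\cite{Marx} proved that MMSA has no fixed-parameter approximation with a ratio depending only on the optimum; see Guruswami et al.~\cite{GLRZ} for recent work on the parameterized problem. From Marx we take the device of a conjunction over hash functions, one of which is injective. He hashes the inputs of the circuit, whereas we hash partially decoded witnesses. Growing and pruning a list of prefixes is familiar from Kushilevitz and Mansour~\cite{KM}. Our translation of gates into agents follows the translation into dual-Horn clauses of Bonnet et al.~\cite{BELM}.

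\paragraph*{Organization of the Paper.}
Section~\ref{sec:model} defines the models. Section~\ref{sec:general} gives the algorithms and the main lower bound. Section~\ref{sec:learning} treats learning, and Section~\ref{sec:linear} treats the linear model. The reductions are proved in full in the appendices.

\section{Model}\label{sec:model}

Both models are those of~\cite{ABBN}.

\subsection{General Discrete Model}

An instance is a weighted bipartite graph between $n$ agents and a set $\points$ of $m$ criteria, with each edge colored blue or red. When $S\subseteq\points$ is offered, an agent with a neighbor in $S$ is classified as positive and takes its cheapest edge into $S$. Each agent breaks ties by a fixed order. The agent is a true positive if the edge is blue. If it is a red edge to $p$, the agent is a false positive, and we say that it \emph{games at $p$}. Write $\TP(S)$ and $\FP(S)$ for the two counts, and put
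\[
\opt_k=\max\{\TP(S):\FP(S)\le k\},\qquad \Lambda=\min\{km,n\}.
\]

\subsection{Linear Model}

Agents start at points of $\mathbb{R}^d$, and $\points$ is a finite set of target points. Moving from $\mathbf x$ to $\mathbf p$ costs $\sum_j\mathbf c[j](\mathbf p[j]-\mathbf x[j])^+$, and an agent will pay at most $1$. Each coordinate is either an improvement coordinate or a gaming coordinate. After the move, the agent's true position $\mathbf y$ agrees with $\mathbf p$ on improvement coordinates and with $\mathbf x$ on gaming coordinates. The agent is qualified if $\mathbf a^*\mathbf y\ge b^*$, where $\mathbf a^*\geq 0$. This defines an instance of the general discrete model.

\section{Algorithmic and Hardness Results}\label{sec:general}

We first give algorithms for a budget of $k$ false positives, and then show that they cannot be substantially improved.

\subsection{Maximize True Positives Subject to a Budget of False Positives}

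The following observation underlies the algorithm of~\cite{ABBN} and is immediate from the model.

\begin{observation}\label{obs}
If $p\in S\subseteq R$, then every agent that games at $p$ under $R$ also games at $p$ under $S$. Every agent that is positive under $S$ is positive under $R$.
\end{observation}

\textbf{Overview of Algorithm~\ref{alg}.} We start with all criteria and discard one only when it exceeds the budget by itself. For $k=0$ this is the algorithm of~\cite{ABBN}.

\begin{algorithm}[h]
\DontPrintSemicolon
$R\leftarrow\points$\;
\While{more than $k$ agents game at some $p\in R$ when $R$ is offered}{$R\leftarrow R\setminus\{p\}$\;}
\Return $R$\;
\caption{Deletion with threshold $k$.}\label{alg}
\end{algorithm}

\begin{theorem}\label{thm:alg}
Given sorted edge lists, Algorithm~\ref{alg} runs in time $O(mn)$. Its output $R$ contains every $S$ with $\FP(S)\le k$, and satisfies $\FP(R)\le\Lambda$ and $\TP(R)\ge\opt_k-\Lambda$.
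\end{theorem}

\begin{proof}
Let $\FP(S)\le k$. While $S\subseteq R$, Observation~\ref{obs} shows that at most $k$ agents game at any $p\in S$, so no element of $S$ is deleted. At termination at most $k$ agents game at each criterion, so $\FP(R)\le\Lambda$. Taking $S$ optimal gives $\TP(R)+\FP(R)\ge\opt_k$. There are at most $m$ rounds, and each agent's choice only moves down its list, which gives the running time.
\end{proof}

\begin{proposition}\label{prop:exact}
An optimal set for budget $k$ can be found in time $O(mn^{k+1})$.
\end{proposition}

\begin{proof}
For each set $G$ of at most $k$ agents, run Algorithm~\ref{alg} with threshold $0$ on the other agents. The output $R_G$ has $\FP(R_G)\le k$. If $G$ is the set of false positives of an optimal $S$, then $S\subseteq R_G$. Every true positive of $S$ is then positive under $R_G$ and lies outside $G$, so it is a true positive of $R_G$.
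\end{proof}

\begin{remark}
For $k\ge1$, randomization improves $km$ to $E=\max\{2k,\,km/\log_2n\}$. While $\FP(R)>E$, delete the criterion chosen by a uniformly random false positive. As long as $R$ contains a fixed optimal $S$, at most $k$ of these agents choose a criterion in $S$. So $S$ survives with probability at least $(1-k/E)^m\ge4^{-km/E}\ge n^{-2}$. Repeat $n^3$ times and keep the output with the most positives.
\end{remark}

\subsection{Hardness Results}

For polynomially large budgets we prove NP-hardness. For small budgets we use the following form of $\mathrm{FPT}\ne\mathrm{W[P]}$, in which the algorithm may depend on the parameter (see~\cite{FG}).

\begin{hypothesis}\label{hyp}
There is no constant $c$ such that, for every fixed $\ell$, satisfiability of circuits of size $s$ with at most $\ell\log_2s$ inputs can be decided in time $O(s^c)$.
\end{hypothesis}

The Exponential Time Hypothesis implies this: pad a 3-CNF on $N$ variables to size $2^{N/\ell}$. The hypothesis is also necessary for part (b) below. If it fails, then encoding the set $G$ of Proposition~\ref{prop:exact} as the input of a circuit computes $\opt_k$ in polynomial time, with an exponent independent of $k$.

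\begin{theorem}\label{thm:main}
Fix rationals $\mu>0$ and $\gamma\in(0,1)$, and a sufficiently small $\eps>0$. On instances with $n$ agents and $m=\lfloor n^\mu\rfloor$ criteria, consider the task of distinguishing the following cases.
\begin{description}
\item[Yes:] $\opt_k\ge n-k$.
\item[No:] Every nonempty $S\subseteq\points$ has $\FP(S)>\Lambda/n^\eps$.
\end{description}
(a) The task is NP-hard for $k=\lfloor n^\gamma\rfloor$.

\noindent
(b) Under Hypothesis~\ref{hyp}, for every $c$ there is a constant $k$ for which the task cannot be solved in time $O(n^c)$.
\end{theorem}

\begin{proof}[Proof sketch]
We encode a satisfying assignment by the disperser neighborhoods of its prefixes. This set is small, while even a much larger set $F$ contains the neighborhoods of only polynomially many strings. We want a monotone circuit that finds these strings from $F$ and tests them.

A monotone circuit can run any computation on a string that is given as its bits together with their complements. The obstacle is that two strings written to the same place merge into something that passes tests which neither passes alone. We therefore store each surviving prefix at the address given by its hash value. Collisions can only help the circuit accept, and some hash function has no collision. So the conjunction over all hash functions is both complete and sound.

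We then compose the circuit with itself and turn its gates into criteria. An agent prefers the predecessors of a gate, which are blue, to the gate, which is red. Offering a gate without justification thus creates false positives. Each agent is copied just often enough that cheating at a gate costs as much as satisfying the subtree below it. Appendix~\ref{app:main} contains the full proof.
\end{proof}

Each guarantee of Theorem~\ref{thm:alg} is therefore tight on its own.

\begin{corollary}\label{cor:main}
Let $m,k$ be as in Theorem~\ref{thm:main}(a), and let $\eps>0$. Unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm does either of the following:
\begin{enumerate}
\item[(i)] return $S$ with $\TP(S)\ge\opt_k-\Lambda/n^\eps$, even with no limit on $\FP(S)$;
\item[(ii)] return a nonempty $S$ with $\FP(S)\le\Lambda/n^\eps$ whenever $\opt_k>0$.
\end{enumerate}
Under Hypothesis~\ref{hyp}, neither is possible in time $f(k)\,\mathrm{poly}(n)$ when $k$ is part of the input.
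\end{corollary}

\begin{proof}
We may assume that $\eps$ is small. Apply Theorem~\ref{thm:main} with $\eps/2$, and put $E=\Lambda/n^{\eps/2}$. For large $n$ we have $k+\Lambda/n^\eps\le E<n$. On a Yes instance, an algorithm of type (i) returns $S$ with $\TP(S)\ge n-E>0$. So both types return a nonempty $S$ with $\FP(S)\le E$. A No instance has no such set.
\end{proof}

In the No case $\opt_k=0$, so no finite approximation ratio is possible within the budget. The construction also settles the exponent for MMSA.

\begin{corollary}\label{cor:mmsa}
For every $\eps\in(0,1/2)$, given a monotone circuit of fan-in at most two and size $s$, it is NP-hard to distinguish whether it accepts some input with at most $s^\eps$ ones or no input with fewer than $s^{1-\eps}$ ones.
\end{corollary}

\section{Learning Results}\label{sec:learning}

Now agents are drawn from a distribution. As in~\cite{ABBN}, the \emph{performance} and \emph{error} of a set are the probabilities of a true positive and of a false positive. With full information a sample reveals all edges of the agent. With partial information the learner offers a set and sees only the edge taken and its color. The learners in~\cite{ABBN} compete with sets of error zero. We compete with $\opt(\eta)$, the best performance of a set with error at most $\eta$.

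\begin{theorem}
Given $\eta,\eps,\delta\in(0,1)$, an efficient partial-information learner returns, with probability at least $1-\delta$, a set with error at most $m\eta+\eps$ and performance at least $\opt(\eta)-m\eta-\eps$. Unless $\mathrm{NP}=\mathrm{RP}$, the factor $m$ cannot be replaced by $m^{1-\lambda}$ for any fixed $\lambda\in(0,1)$. This holds even with full information, $\delta=1/3$, and time polynomial in $m$, $1/\eta$ and $1/\eps$.
\end{theorem}

\begin{proof}
Follow Algorithm~\ref{alg}, offering the current set to $\lceil2m^2\eps^{-2}\ln(2m(m+1)/\delta)\rceil$ fresh samples in each round. Delete a criterion if the fraction of samples gaming at it exceeds $\eta+\eps/(2m)$, and stop if there is none. By Hoeffding's inequality, with probability at least $1-\delta$ all estimates in the at most $m+1$ rounds are accurate to within $\eps/(2m)$. Observation~\ref{obs} then shows that every set of error at most $\eta$ survives, and each remaining criterion contributes error at most $\eta+\eps/m$. Both guarantees follow as in Theorem~\ref{thm:alg}.

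For the lower bound, take the uniform distribution on an instance of Theorem~\ref{thm:main}(a) with $\gamma=\mu=1/3$. Set $\eta=k/n$ and $\eps=1/n$. For large $n$, the improved learner loses at most $km^{1-\lambda}+1\le\Lambda/n^{\lambda/4}$ true positives. As in Corollary~\ref{cor:main}, its output certifies a Yes instance with probability at least $2/3$.
\end{proof}

\section{Hardness Results Specific to the Linear Model}\label{sec:linear}

In the linear model a finite approximation ratio is possible, because colors are determined by a threshold.

\begin{proposition}\label{prop:single}
In the linear model, if $\opt_k>0$, then some single target $\mathbf p$ has $\FP(\{\mathbf p\})\le k$ and $\TP(\{\mathbf p\})\ge1$. This gives an $n$-approximation.
\end{proposition}

\begin{proof}
Take an inclusion-minimal $S$ with $\FP(S)\le k$ and $\TP(S)\ge1$. Let $\mathbf p\in S$ maximize the contribution of the improvement coordinates to $\mathbf a^*\mathbf p$. An agent with a red edge to $\mathbf p$ has only red edges into $S$, so $\FP(\{\mathbf p\})\le k$. If $\mathbf p$ had no blue edge, removing it would lose no true positive and create no false positive, contrary to minimality.
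\end{proof}

Little more can be achieved, even with four features.

\begin{theorem}\label{thm:linear}
Parts (a) and (b) of Theorem~\ref{thm:main} hold in the linear model with one improvement coordinate and three gaming coordinates, for the following cases.
\begin{description}
\item[Yes:] $\opt_k>\Lambda/n^\eps$.
\item[No:] Every $S\subseteq\points$ has $\TP(S)\le n^\eps\,\FP(S)$.
\end{description}
\end{theorem}

\begin{proof}[Proof sketch]
We number the gates in topological order and use this number as the improvement coordinate. An agent's threshold is placed between its red gate and the predecessors of that gate. The gaming coordinates make all other targets unaffordable. Appendix~\ref{app:linear} gives the coordinates and the proof.
\end{proof}

\begin{corollary}
Let $m,k$ be as in Theorem~\ref{thm:main}(a), and let $\eps>0$. Unless $\mathrm P=\mathrm{NP}$, no polynomial-time algorithm for the linear model in $\mathbb{R}^4$ achieves either of the following:
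\begin{enumerate}
\item[(i)] $\TP(S)\ge\opt_k-\Lambda/n^\eps$ together with $\FP(S)\le\Lambda/n^\eps$;
\item[(ii)] $\TP(S)\ge\opt_k/\rho_1$ together with $\FP(S)\le\rho_2k$, where $\rho_1\rho_2\le\Lambda/(kn^\eps)$.
\end{enumerate}
\end{corollary}

\begin{proof}
We may assume that $\eps$ is small. On a large Yes instance of Theorem~\ref{thm:linear} with parameter $\eps/3$, either guarantee gives $\TP(S)>n^{\eps/3}\FP(S)$.
\end{proof}

Taking $\mu=1$ and $\gamma$ small shows that the ratio $n$ in Proposition~\ref{prop:single} cannot be improved to $n^{1-\eps}$.

\appendix
\section{Missing Proofs of Section~\ref{sec:general}}\label{app:main}

We identify an input $x\in\{0,1\}^M$ of a monotone circuit with the set $F\subseteq[M]$ of its ones. Inputs count as gates.

\subsection{Decoding a Disperser Without Negations}

For a map $\Gamma:\{0,1\}^N\times[D]\to[M]$, call $\Gamma(u)=\{\Gamma(u,y):y\in[D]\}$ the set of neighbors of $u$. For $L\le2^N$, call $\Gamma$ an \emph{$(L,K)$-disperser} if every set of $L$ strings has at least $K$ neighbors in total. Then $K\le\min\{M,LD\}$. Moreover, a set $F$ with $|F|<K$ contains $\Gamma(u)$ for fewer than $L$ strings $u$.

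\begin{lemma}\label{lem:decode}
Let $V$ be a Boolean circuit with $N$ inputs, let $g$ divide $N$, and let $\Gamma$ be an $(L,K)$-disperser given by a circuit. One can construct a monotone circuit $C$ with $M$ inputs such that:
\begin{enumerate}
\item[(i)] if $V$ is satisfiable, then $C$ accepts a set of size at most $gD$;
\item[(ii)] otherwise, $C$ accepts no set of size less than $K$.
\end{enumerate}
The time is polynomial in $L$, $M$, $D$, $2^{N/g}$ and the sizes of the two given circuits.
\end{lemma}

\begin{proof}
We allow constant gates and remove them at the end.

\emph{Registers.} A register $\rho$ consists of $2N$ wires $\rho_{j,b}$, for $j\in[N]$ and $b\in\{0,1\}$. It \emph{covers} a string $u$ if $\rho_{j,u_j}=1$ for all $j$. It \emph{equals} $u$ if, in addition, its other wires are $0$. It is \emph{blank} if all its wires are $0$.

Given a circuit $\varphi$ on $N$ bits, push its negations to the inputs, and read the literals $u_j$ and $\neg u_j$ from $\rho_{j,1}$ and $\rho_{j,0}$. This gives a monotone circuit $\varphi^+$ of proportional size, with $\varphi^+(\rho)=\varphi(u)$ whenever $\rho$ equals $u$. By monotonicity, $\varphi^+(\rho)=1$ whenever $\rho$ covers a string that $\varphi$ accepts.

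Let $\varphi_{y,e}(u)$ test whether $\Gamma(u,y)=e$, and define
\[
\mathrm{test}(\rho)=\bigwedge_{y\in[D]}\ \bigvee_{e\in[M]}\bigl(x_e\wedge\varphi_{y,e}^+(\rho)\bigr).
\]
If $\rho$ equals $u$, then $\mathrm{test}(\rho)=1$ exactly when $\Gamma(u)\subseteq F$. If $\rho$ covers $u$ and $\Gamma(u)\subseteq F$, then $\mathrm{test}(\rho)=1$.

Split $[N]$ into $g$ equal blocks. Let $B_i$ be the set of the $\beta=2^{N/g}$ strings that vanish outside block $i$. For $v\in B_i$, the register $\mathrm{ext}_v(\rho)$ copies $\rho$ outside block $i$. For $j$ in block $i$, its wire $(j,v_j)$ is $\rho_{j,0}$ and its wire $(j,1-v_j)$ is $0$. If $u$ vanishes on block $i$ and $\rho$ covers (respectively, equals) $u$, then $\mathrm{ext}_v(\rho)$ covers (respectively, equals) $u+v$. If $\rho$ is blank, so is $\mathrm{ext}_v(\rho)$.

\emph{The circuit.} Choose a prime $q$ with $gN(L\beta)^2<q\le2gN(L\beta)^2$. For $z\in\mathbb F_q$, put $h_z(u)=\sum_ju_jz^{j-1}\in\mathbb F_q$. This hash is additive on strings with disjoint supports, and two distinct strings collide for fewer than $N$ values of $z$.

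For $z,a\in\mathbb F_q$, let $X(z,0,a)$ be the constant register that equals $0^N$ if $a=0$ and is blank otherwise. For $i=1,\dots,g$, define, wire by wire,
\begin{align*}
Y(z,i,a)&=\bigvee_{v\in B_i}\mathrm{ext}_v\bigl(X(z,i-1,a-h_z(v))\bigr),\\
X(z,i,a)&=Y(z,i,a)\wedge\mathrm{test}\bigl(Y(z,i,a)\bigr).
\end{align*}
With $\mathrm{acc}(\rho)=(\rho_{1,0}\vee\rho_{1,1})\wedge V^+(\rho)$, the output is
\[
C=\bigwedge_{z\in\mathbb F_q}\ \bigvee_{a\in\mathbb F_q}\mathrm{acc}\bigl(X(z,g,a)\bigr).
\]
There are $O(gq^2)$ registers $X$ and $Y$, so the construction takes the stated time.

\emph{Proof of (i).} Let $V(w)=1$, and let $w^i$ be $w$ with all blocks after the $i$th set to zero. Take $F=\bigcup_{i=1}^g\Gamma(w^i)$, which has size at most $gD$. Fix any $z$. If $X(z,i-1,h_z(w^{i-1}))$ covers $w^{i-1}$, then the term $v=w^i-w^{i-1}$ shows that $Y(z,i,h_z(w^i))$ covers $w^i$. This register passes the test, so $X(z,i,h_z(w^i))$ covers $w^i$. By induction, $X(z,g,h_z(w))$ covers $w$. Hence $C$ accepts $F$.

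\emph{Proof of (ii).} Fix $F$ with $|F|<K$. Define $W_0=\{0^N\}$ and
\[
U_i=\{u+v:u\in W_{i-1},\ v\in B_i\},\qquad W_i=\{u\in U_i:\Gamma(u)\subseteq F\}.
\]
These sets do not depend on $z$. The disperser property gives $|W_i|\le L$, so $|U_i|\le L\beta$. At most $gN(L\beta)^2<q$ values of $z$ cause a collision within some $U_i$. Fix $z$ such that $h_z$ is injective on every $U_i$.

We claim that $X(z,i,a)$ equals $u$ if some $u\in W_i$ has $h_z(u)=a$, and is blank if there is no such $u$. This holds for $i=0$. Assume it for $i-1$. The nonblank terms in $Y(z,i,a)$ then correspond exactly to the strings of $U_i$ with hash $a$, and each term equals its string. There is at most one such string. So $Y(z,i,a)$ is blank or equals that string $u$. In the second case the test keeps the register if $u\in W_i$ and makes it blank otherwise. This proves the claim.

Thus each $X(z,g,a)$ is blank or equals a string. Since $V$ is unsatisfiable, $\mathrm{acc}$ is $0$ on all of them, and $C$ rejects $F$.

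Finally, replace the constant $1$ by $\bigvee_ex_e$ and the constant $0$ by $\bigwedge_ex_e$. Nothing changes unless $F=\emptyset$, which is now rejected, or $F=[M]$, which is now accepted. As $K\le M$, both conclusions still hold.
\end{proof}

\subsection{Choosing the Disperser}

We use two published constructions. In both, $\Gamma$ is computable in time polynomial in $N$.

\begin{fact}[{\cite[Theorem 1.3]{GUV}}, with error $1/2$]\label{fact:guv}
For every constant $\theta>0$ and all $2\le L\le2^N$, there is a map $\Gamma$ with $D=O\bigl((N\log L)^{1+1/\theta}\bigr)$ and $M\le D^2L^{1+\theta}$, such that every set $U$ of at most $L$ strings has at least $D|U|/2$ neighbors.
\end{fact}

\begin{fact}[{\cite[Theorem 1.9]{Zuc}}, with density $2^{-\Omega(N)}$]\label{fact:zuc}
For all constants $\delta,\theta\in(0,1)$ and all large $N$, there is a map $\Gamma$ with $D=O(1)$ and $M=2^{\Omega(N)}$, such that every set of at least $2^{\delta N}$ strings has at least $M^{1-\theta}$ neighbors. The implied constants depend on $\delta$ and $\theta$.
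\end{fact}

Fix a small constant $\alpha>0$ with $1/\alpha$ an integer. Let $V$ be a circuit of size $s_0$, assumed large throughout. We apply Lemma~\ref{lem:decode} in one of two settings, and write $\kappa=gD$.

\emph{Setting (a): $V$ is arbitrary.} Add dummy inputs so that $N=s_0$, and let $g=N$. Let $K$ be a fixed integer power of $N$ with $N^{5+8/\alpha}\le K^{\alpha/4}$. Apply Fact~\ref{fact:guv} with $L=2K$ and $\theta=\alpha/2$. This gives an $(L,K)$-disperser with $D\le N^{2+4/\alpha}$. Hence $\kappa\le K^\alpha$ and $M\le K^{\alpha/4}(2K)^{1+\alpha/2}\le K^{1+\alpha}$. The construction takes polynomial time.

\emph{Setting (b): $V$ has at most $\ell\log_2s_0$ inputs, with $\ell\ge2$ fixed.} Add dummy inputs so that $N=\ell\lceil\log_2s_0\rceil$, and let $g=\ell$. Apply Fact~\ref{fact:zuc} with $\delta=1/\ell$ and $\theta=\alpha/2$. This gives an $(L,K)$-disperser with $L=2^{N/g}\le2s_0$ and $K=\lfloor M^{1-\alpha/2}\rfloor$. Again $M\le K^{1+\alpha}$, and so $M\le(LD)^2=O(s_0^2)$. Here $\kappa$ is a constant. The construction takes time $O(s_0^{c_0})$, where $c_0$ does not depend on $\ell$.

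In both settings, rewrite $C$ with binary AND and OR gates, and then subdivide every wire by a unary gate, called a \emph{buffer}. We may assume that the output is a binary gate and feeds no other gate. Let $s$ be the resulting number of gates, and put
\[
t=\left\lceil\frac{\log s}{\alpha\log K}\right\rceil,\qquad Q=K^t.
\]
In both settings $K\ge s_0^{\Omega(1)}$, so $t$ is bounded by a constant. We have
\begin{equation}\label{eq:par}
K\le M\le s\le Q^\alpha,\qquad M^t\le Q^{1+\alpha},\qquad Q\le s^{1+1/\alpha}.
\end{equation}
Moreover, $\kappa^t\le Q^\alpha$ in setting (a), and $\kappa^t$ is bounded by a constant in setting (b).

\subsection{From Gates to Agents}

Take a copy $C_\sigma$ of $C$ for each sequence $\sigma\in[M]^j$ with $0\le j<t$, and let $r_\sigma$ be its output. For $\sigma\in[M]^t$, let $r_\sigma$ be a new input, called a \emph{leaf}. Identify input $e$ of $C_\sigma$ with $r_{\sigma e}$. This gives a monotone circuit $C^*$ whose output is the \emph{root} $r_\emptyset$. The gates of $C^*$ are the criteria.

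A \emph{gate agent} has a \emph{head} $p$ and a \emph{body} $B$. It has a red edge to $p$ and cheaper blue edges to the elements of $B$. So it games under $S$ exactly when $p\in S$ and $B\cap S=\emptyset$. We create the following gate agents.
\begin{itemize}
\item For an OR gate or buffer $p$ that is not an input of $C_\sigma$, we create $K^{t-|\sigma|}$ agents with head $p$, whose body is the set of predecessors of $p$.
\item For an AND gate $p$ that is not an input of $C_\sigma$, and for each predecessor $p'$ of $p$, we create $K^{t-|\sigma|}$ agents with head $p$ and body $\{p'\}$.
\item For each leaf $p$, we create one agent with head $p$ and empty body.
\end{itemize}
The agents in the first two items \emph{belong to} $\sigma$. The agent of a leaf $r_\sigma$ also belongs to $\sigma$. We will add $Q$ further agents. By~\eqref{eq:par}, the total number of agents is then at most
\begin{equation}\label{eq:size}
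\sum_{j<t}2sM^jK^{t-j}+M^t+Q\le4tsM^t\le Q^{1+3\alpha}.
\end{equation}
Every gate is the head of some agent, so the same bound holds for the number of criteria.

For an offered set $S$, let $f(\sigma)$ count the gaming agents that belong to $\sigma$ or to an extension of $\sigma$.

\begin{lemma}\label{lem:tree}
If $V$ is satisfiable, then some $S$ containing the root makes at most $\kappa^t$ gate agents game. If $V$ is unsatisfiable, then for all $S$ and $\sigma$, $r_\sigma\in S$ implies $f(\sigma)\ge K^{t-|\sigma|}$.
\end{lemma}

\begin{proof}
Suppose $C$ accepts $F$ with $|F|\le\kappa$. Set exactly the leaves indexed by $F^t$ to $1$, and let $S$ be the set of gates that evaluate to $1$. By downward induction, $r_\sigma\in S$ for all $\sigma\in F^j$, so $S$ contains the root. If a non-leaf gate is in $S$, then each of its bodies meets $S$. So only the $|F|^t$ agents of the chosen leaves game.

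For the second statement we use downward induction on $j=|\sigma|$. The case $j=t$ is immediate. Let $j<t$ and $r_\sigma\in S$. If an agent belonging to $\sigma$ games, so do all $K^{t-j}$ of its copies. Otherwise put $F=\{e:r_{\sigma e}\in S\}$. Proceeding in topological order, every gate of $C_\sigma$ that lies in $S$ evaluates to $1$ on $F$. Thus $C$ accepts $F$, and $|F|\ge K$ by Lemma~\ref{lem:decode}. Therefore $f(\sigma)\ge\sum_{e\in F}f(\sigma e)\ge K\cdot K^{t-j-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mmsa}]
Use setting (a) with $\alpha\le\eps/3$. The size of $C^*$ lies between $Q$ and $Q^{1+3\alpha}$. If $V$ is satisfiable, the proof of Lemma~\ref{lem:tree} gives an accepted set of at most $Q^\alpha$ leaves. Suppose $V$ is unsatisfiable and $C^*$ accepts a set of leaves. Offer the gates that evaluate to $1$. Exactly the agents of those leaves game, so there are at least $Q$ such leaves by Lemma~\ref{lem:tree}.
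\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{app:scale}

Use setting (a) for part (a) and setting (b) for part (b). In part (b), read $\gamma$ as $0$. Put $\nu=\min\{\mu,1-\gamma\}$. Choose $\alpha\le\eps/5$, with $\alpha<\gamma$ in part (a). Let
\[
n=\bigl\lceil Q^{(1+3\alpha)/\nu}\bigr\rceil,\qquad m=\lfloor n^\mu\rfloor.
\]
In part (a), let $k=\lfloor n^\gamma\rfloor$ and $r=\lfloor k/Q^\alpha\rfloor$. Then $r\ge1$, since $n\ge Q$ and $\alpha<\gamma$. In part (b), let $k$ be a constant upper bound on $\kappa^t$, and let $r=1$. In both parts, for large $Q$,
\[
r\kappa^t\le k,\qquad rQ^{1+3\alpha}\le n^{\gamma+\nu}\le n,\qquad Q^{1+3\alpha}\le n^\mu,\qquad r\ge \frac{k}{2Q^\alpha}.
\]
We also have $Q^{1-\alpha}\ge(n/2)^{\nu(1-\alpha)/(1+3\alpha)}\ge n^{\nu-4\alpha}/2$ and $\Lambda\le2kn^\nu$. Hence, for large $n$,
\begin{equation}\label{eq:gap}
rQ\ge\frac{kn^{\nu-4\alpha}}4\ge\frac{\Lambda}{8n^{4\alpha}}>\frac{\Lambda}{n^\eps}.
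\end{equation}

Build the instance as follows. Inequality~\eqref{eq:size} and the bounds above leave room for each step.
\begin{enumerate}
\item Add new criteria until there are $m$.
\item Give each gate agent whose head is not the root a blue edge to the root, more expensive than its other edges. This does not change when it games.
\item Add $Q$ \emph{guards}. Each has a blue edge to the root and more expensive red edges to all other criteria.
\item Replace every agent by $r$ copies. Then add agents whose only edge is a blue edge to the root, until there are $n$ agents.
\end{enumerate}

If $V$ is satisfiable, the set from Lemma~\ref{lem:tree} contains the root, so every agent is positive. At most $r\kappa^t\le k$ agents game. Thus $\opt_k\ge n-k$.

Suppose $V$ is unsatisfiable and $S\ne\emptyset$. If $S$ omits the root, then all $rQ$ guards game. If $S$ contains the root, then at least $rQ$ gate agents game, by Lemma~\ref{lem:tree}. By~\eqref{eq:gap}, this is a No instance.

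In setting (a) the reduction takes polynomial time, which proves (a). In setting (b), \eqref{eq:par} shows that $n$ and the running time are $O(s_0^{c_1})$, where $c_1$ depends on $\mu$ and $\eps$ but not on $\ell$. If the task could be solved in time $O(n^c)$ for every constant $k$, then satisfiability of $V$ could be decided in time $O(s_0^{c_1(c+1)})$ for every $\ell$. This contradicts Hypothesis~\ref{hyp} and proves (b). \qed

\section{Missing Proofs of Section~\ref{sec:linear}}\label{app:linear}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Start with the gate agents, without the extra edges to the root. Add $Q$ \emph{reward agents}, whose only edge is a blue edge to the root. With the parameters of Appendix~\ref{app:scale}, take $r$ copies of every agent, and pad to $n$ agents and $m$ criteria with isolated vertices.

\emph{The gap.} If $V$ is satisfiable, Lemma~\ref{lem:tree} and~\eqref{eq:gap} give $\opt_k\ge rQ>\Lambda/n^\eps$.

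Suppose $V$ is unsatisfiable, and fix $S$. Copying agents preserves ratios, so we may take $r=1$. Suppose some agent belonging to $\sigma$ is a true positive, where $|\sigma|=j<t$. Then $S$ contains a gate of $C_\sigma$. If an agent belonging to $\sigma$ games, then $f(\sigma)\ge K^{t-j}$. If none does, we can follow predecessors within $S$ until we reach an input $r_{\sigma e}$, and Lemma~\ref{lem:tree} gives $f(\sigma)\ge K^{t-j-1}$.

At most $2sK^{t-j}$ agents belong to $\sigma$, so at most $2sKf(\sigma)$ of them are true positives. For each $j$ we have $\sum_{|\sigma|=j}f(\sigma)\le\FP(S)$. Leaf agents are never true positives. The $Q$ reward agents are true positives only if $S$ contains the root, and then $\FP(S)\ge Q$. Altogether,
\[
\TP(S)\le(2sKt+1)\,\FP(S)\le Q^{3\alpha}\,\FP(S)\le n^\eps\,\FP(S).
\]

\emph{The embedding.} List the non-buffer gates of $C^*$ so that each comes before the gates it depends on. Give the $i$th one the label $3i$. If it is not a leaf, give the two buffers feeding it the labels $3i+1$ and $3i+2$. Every label in a body then exceeds the label of the head. Let $H$ be the largest label plus one.

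Coordinates $1,2,3$ are gaming coordinates and coordinate $4$ is an improvement coordinate. Set
\[
\mathbf c=\bigl(1,1,1,\tfrac1{4H}\bigr),\qquad\mathbf a^*=(0,1,1,2),\qquad b^*=0.
\]
A buffer with label $\tau$ is the target $(\tau,-\tau,-H,\tau)$. Any other gate with label $\tau$ is the target $(-H,-H,-\tau,\tau)$. The isolated criteria are $(0,0,0,H+i)$ for $i=1,2,\dots$.

An agent starts at $(u',-u,-v,\,T+\frac12-4H)$, with the parameters below. Gates are named by their labels, and $\theta=(T+\frac14-h)/(4H)$, which lies in $(0,\frac14)$ where it is used.
\begin{center}
\begin{tabular}{l|cccc}
agent & $u$ & $u'$ & $v$ & $T$\\\hline
head a binary gate $h$, body $\{b,\dots,b'\}\subseteq\{h+1,h+2\}$ & $b$ & $b'$ & $h+\theta$ & $b'$\\
head a buffer $h$, body $\{b\}$ & $h+\theta$ & $h$ & $b$ & $b$\\
head a leaf $h$ & $H$ & $H$ & $h$ & $h$\\
reward agent, with root $h$ & $0$ & $0$ & $h$ & $h$\\
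isolated agent & $0$ & $0$ & $0$ & $0$
\end{tabular}
\end{center}

Moving to the target with label $\tau$ costs $I(\tau)=1+(\tau-T-\frac12)/(4H)$ in coordinate $4$. Thus $I(\tau)>3/4$ always, and $I(\tau)>1$ if $\tau>T$. The isolated criteria are unaffordable for the same reason. The gaming coordinates add $(\tau-u')^++(u-\tau)^+$ for a buffer, and $(v-\tau)^+$ for any other gate.

In every row, a gate that is not an intended neighbor either has $\tau>T$ or has gaming cost at least $1$. So it is unaffordable. In the first two rows, the body has gaming cost $0$ and total cost at most $1-\frac1{8H}$, while the head costs $\theta+I(h)=1-\frac1{16H}$. In the next two rows, the intended neighbor costs $1-\frac1{8H}$. So each agent has exactly the intended edges, with the body cheaper than the head.

Finally, an agent that moves to label $\tau$ has true position $(u',-u,-v,\tau)$. It is qualified exactly when $\tau\ge(u+v)/2$. In the first two rows this threshold lies strictly between $h$ and $b$, so the head is red and the body is blue. For a leaf agent the threshold exceeds $h$, and for a reward agent it is below $h$. All colors are as intended.
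\end{proof}

\end{document}
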